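\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1. #2.}\ }
\newcommand{\topic}[1]{\par\medskip\noindent\textit{#1.}\ }
\title[Threshold scattering and asymptotic velocities]{Threshold scattering and asymptotic velocities for the NLS with competing powers in all dimensions}
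\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider
\[
 i\partial_tu+\Delta u=-|u|^{4/d}u+|u|^pu,\qquad (t,x)\in\R\times\R^d,
\]
for every $d\ge1$ and every mass-supercritical $p$ up to and including the energy-critical power. We show that all $H^1$ solutions whose mass does not exceed that of the mass-critical ground state $Q$ scatter. Yang, Zhang, and Liu recently obtained the case $d=2$, $p=4$. Our theorem follows from a result for arbitrary mass: every solution is asymptotically free outside arbitrarily thin cones around finitely many rays, and each ray carries at least the mass of $Q$. The decomposition holds for bounded solutions with general nonlinearities, and it proves the weak soliton resolution conjecture of Hassell, Jia, and Wu.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the long-time behavior of $H^1$ solutions of the nonlinear Schr\"odinger equation (NLS)
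\begin{equation}\label{eq:nls}
 i\partial_tu+\Delta u=-|u|^{4/d}u+|u|^pu,\qquad u(0)=u_0\in H^1(\R^d),
\end{equation}
where $d\geq1$ and
\begin{equation}\label{eq:p}
 \tfrac4d<p<\infty\quad(d\le2),\qquad \tfrac4d<p\le\tfrac4{d-2}\quad(d\ge3).
\end{equation}
The choice $d=2$, $p=4$ is the planar cubic--quintic NLS. Put $q:=2+4/d$. The flow conserves
\[
 M(u):=\|u\|_2^2,\qquad
 E(u):=\tfrac12\|\nabla u\|_2^2-\tfrac1q\|u\|_q^q+\tfrac1{p+2}\|u\|_{p+2}^{p+2}.
\]
It is invariant under $u\mapsto\overline{u(-t,x)}$ and under the Galilean boosts $u\mapsto e^{i(\xi\cdot x-|\xi|^2t)}u(t,x-2t\xi)$. All solutions are global \cite{Caz,TVZ}, and they are bounded in $H^1$ because $E\ge\frac12\|\nabla u\|_2^2-CM$.

Let $Q$ be the positive radial solution of $-\Delta Q+Q=Q^{1+4/d}$, and let $m_Q:=M(Q)$. Weinstein's inequality \cite{W} reads
\begin{equation}\label{eq:GN}
 \|f\|_q^q\le\frac q2\Bigl(\frac{M(f)}{m_Q}\Bigr)^{2/d}\|\nabla f\|_2^2 .
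\end{equation}
At large spatial scales \eqref{eq:nls} reduces to the mass-critical equation
\begin{equation}\label{eq:mc}
 i\partial_tU+\Delta U=-|U|^{4/d}U,
\end{equation}
whose solutions scatter below mass $m_Q$ \cite{D} but need not scatter at mass $m_Q$. We address two questions. \emph{Does every solution of \eqref{eq:nls} of mass $m_Q$ scatter, whatever $d$ and $p$ are? What replaces scattering when the mass is larger?}

\subsection{Related work}
\topic{Scattering up to the threshold}
For $M(u_0)<m_Q$, scattering was proved by Cheng \cite{C} for energy-subcritical $p$ and $d\le4$. Luo \cite{Luo} treated the energy-critical power. The threshold results we know of concern $d=2$, $p=4$. Carles and Sparber \cite{CS} assumed finite variance, Murphy \cite{M} assumed radial symmetry, and Yang, Zhang, and Liu \cite{YZL} removed both assumptions. The last paper is the starting point of this one.

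\topic{Solutions of arbitrary mass}
Tao \cite{T} constructed a compact attractor for bounded solutions of intercritical equations in dimensions $d\ge5$. Decompositions into a free wave and a weakly localized part were obtained in \cite{LS,SW} under symmetry or localization assumptions. Using Tao's theorem, Jia \cite{J} proved that bounded solutions of the focusing $\dot H^{1/2}$-critical NLS with $d\ge5$ scatter in $H^1$ away from finitely many rays, each of which lies at or above the ground-state threshold. He notes that mass-critical and energy-critical terms require new ideas.

For a class of energy-subcritical nonlinearities on $\R^3$, Hassell, Jia, and Wu \cite{HJW} conjectured that every solution scatters in $L^2$ away from finitely many rays. They call this the \emph{weak soliton resolution conjecture}. They proved it for $H^2$ solutions that are assumed to be small in $L^\infty$ outside finitely many thin cones.

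\begin{table}[ht]
\caption{Long-time behavior for \eqref{eq:nls}}
\centering\footnotesize
\begin{tabular}{llll}
\hline
Range & Data & Conclusion & Reference\\
\hline
$d\le4$, $p$ subcritical & $M<m_Q$ & scattering & \cite{C}\\
$d=2$, $p=4$ & $M=m_Q$, radial or finite variance & scattering & \cite{M,CS}\\
$d=2$, $p=4$ & $M=m_Q$ & scattering & \cite{YZL}\\
\hline
all $d$, $p$ & $M\le m_Q$ & scattering & Theorem~\ref{thm:1}\\
all $d$, $p$ & any mass & free wave and clusters & Theorems~\ref{thm:2}, \ref{thm:3}\\
\hline
\end{tabular}
\end{table}

\subsection{The main results}
\begin{theorem}[Threshold scattering]\label{thm:1}
Let $d\ge1$ and assume \eqref{eq:p}. If $u_0\in H^1$ and $M(u_0)\le m_Q$, then the solution of \eqref{eq:nls} lies in $L^q_{t,x}(\R\times\R^d)$, and there are $u_\pm\in H^1$ with
\[
 \|u(t)-e^{it\Delta}u_\pm\|_{H^1}\to0\qquad(t\to\pm\infty).
\]
For every $m>m_Q$ there is a solution of mass $m$ that does not scatter.
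\end{theorem}

The next theorem does not use the special form of \eqref{eq:nls}. Let $F(z)=\mathsf g(|z|)z$ with $\mathsf g$ real-valued. Assume that $F$ is $C^1$ on $\R^2$ and that
\begin{equation}\label{eq:F}
 |F'(z)|\lesssim|z|^{4/d}+|z|^p\quad\text{for some $p$ as in \eqref{eq:p}}.
\end{equation}
Fix the admissible pair
\[
 (a,r):=(6,6)\ \ (d=1),\qquad(3,6)\ \ (d=2),\qquad\bigl(2,\tfrac{2d}{d-2}\bigr)\ \ (d\ge3).
\]

\begin{definition}[Bounded solution]
A bounded solution of $i\partial_tu+\Delta u=F(u)$ is a function $u\in C([0,\infty);H^1)$ that satisfies Duhamel's formula and
\begin{equation}\label{eq:bounded}
 \sup_{T\ge0}\|u\|_{(L^\infty_tH^1_x\cap L^a_tW^{1,r}_x)([T,T+1]\times\R^d)}<\infty .
\end{equation}
\end{definition}

If $p$ is energy-subcritical, the local theory \cite{Caz} shows that \eqref{eq:bounded} is equivalent to $\sup_t\|u(t)\|_{H^1}<\infty$. Suppose instead that $d\ge3$ and $F(z)=\lambda|z|^{p_1}z+|z|^pz$, with $\lambda\in\R$ and $0<p_1<p\le4/(d-2)$. Then \cite[Theorem~1.1]{TVZ} bounds all Strichartz norms of $u$ and $\nabla u$ on a unit interval in terms of the $H^1$ norm of the data. In particular, every solution of \eqref{eq:nls} is a bounded solution.

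For $t>0$, the velocity distribution of $u$ is the measure
\[
 d\mu_t(y):=t^d|u(t,ty)|^2\,dy .
\]

\begin{theorem}[Scattering away from finitely many rays]\label{thm:2}
Assume \eqref{eq:F}, and let $u$ be a bounded solution. Then $e^{-it\Delta}u(t)$ has a weak limit $u_+$ in $H^1$. There are a finite set $\Lambda\subset\R^d$ and numbers $m_v>0$, $v\in\Lambda$, such that the following hold as $t\to\infty$.
\begin{enumerate}
\item[(i)] Against bounded continuous functions,
\[
 \mu_t\rightharpoonup\mu:=2^{-d}|\widehat{u_+}(y/2)|^2\,dy+\sum_{v\in\Lambda}m_v\delta_v .
\]
In particular, $M(u)=M(u_+)+\sum_vm_v$.
\item[(ii)] For every $\varepsilon>0$,
\[
 \|u(t)-e^{it\Delta}u_+\|_{L^2(\{x:\ |x-vt|>\varepsilon t\text{ for all }v\in\Lambda\})}\to0 .
\]
\item[(iii)] For every closed halfspace $\Pi$ disjoint from $\Lambda$,
\[
 \|u(t)-e^{it\Delta}u_+\|_{H^1(t\Pi)}\to0 .
\]
\end{enumerate}
The solution scatters forward in $H^1$ if and only if $\Lambda=\varnothing$. In that case $u\in L^q_{t,x}([0,\infty)\times\R^d)$.
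\end{theorem}

The nonlinearities of \cite{HJW} satisfy \eqref{eq:F} with $d=3$ and $p<4$, and their solutions are bounded in $H^1$. Hence (ii) proves the conjecture of \cite{HJW}, for $H^1$ data. It also covers the three-dimensional cubic--quintic NLS, which is left open there.

\begin{theorem}[Mass and energy of the clusters]\label{thm:3}
For every solution of \eqref{eq:nls}, we have $m_v\ge m_Q$ for all $v\in\Lambda$, and
\begin{equation}\label{eq:energy}
 E(u)=\frac12\|\nabla u_+\|_2^2+\frac18\sum_{v\in\Lambda}m_v|v|^2
 -\frac{dp-4}{4(p+2)}\lim_{T\to\infty}\frac1T\int_0^T\|u(t)\|_{p+2}^{p+2}\,dt .
\end{equation}
The existence of the limit is part of the statement. The constant $m_Q$ cannot be increased.
\end{theorem}

Thus there are at most $M(u)/m_Q$ rays. To our knowledge, Theorems~\ref{thm:2} and~\ref{thm:3} are new also for the planar cubic--quintic NLS.

\begin{remark}
These results fall short of full soliton resolution, since we do not identify the solution inside the cones. In the convex hull of $\Lambda$ we obtain convergence only in $L^2$, whereas \cite{J} obtains it in $H^1$ for the equation treated there.
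\end{remark}

\subsection{Difficulties and strategy of the proof}
At mass $m_Q$, the inequality \eqref{eq:GN} gives no control of the gradient, and a remainder of vanishing mass may carry the energy. In \cite{YZL} this is overcome for a minimal nonscattering solution. That argument uses a profile decomposition, planar interaction Morawetz estimates, and the classification in \cite{D2}, which is stated for $d\le15$. Above $m_Q$ the minimality is lost. We study an arbitrary solution through $\mu_t$, and the only large-data scattering theorem that we use is \cite{D}.

\topic{Convergence of the velocity distribution}
The Morawetz identity makes $t\mapsto\int|x_1-bt|\,|u|^2dx$ convex, up to integrable errors, as long as little mass lies near the hyperplane $x_1=bt$. We cannot predict where the mass will be. We therefore maximize over $b$ with a quadratic penalty. At a maximizer the second derivative in $b$ is bounded above, and this derivative is the mass density. So the maximizing hyperplane automatically avoids all concentrations, and the maximum is almost convex in $t$. This step is the main new idea. It is inspired by the use of a maximum in Graf's vector field \cite{G} and by Derezi\'nski's asymptotic velocity \cite{De} in $N$-body scattering.

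\topic{Scattering in cones}
Away from the heavy atoms of $\mu$, the nonlinear potential is small on each dyadic time interval. We also get a propagation estimate for $-2i\nabla-x/t$, of the kind used in \cite{G,N,HJW}. A first-order correction of the cutoff, as in \cite{G}, and a localization in the interaction picture, as in \cite{SW}, then give square summability over the dyadic intervals.

\topic{Exterior kinetic energy}
For the gradient we use the splitting into fast and slow waves across a moving hyperplane from \cite{YZL}; see also \cite{HJW}. Lemmas~\ref{lem:small}, \ref{lem:cross}, and~\ref{lem:dyadic} adapt Proposition~4.3 and Lemmas~4.7 and~4.6 of \cite{YZL}, respectively.

\topic{The threshold}
Near an atom of mass less than $m_Q$, the solution is close to a solution of \eqref{eq:mc} on long blocks of dyadic intervals. An induction backward in time then removes the atom. A nonscattering solution of mass $m_Q$ therefore has $\mu=m_Q\delta_v$. After a boost, \eqref{eq:energy} gives $E\le0$, which contradicts \eqref{eq:GN}.

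\subsection{Organization of the paper}
Section~\ref{sec:pre} fixes notation. Section~\ref{sec:vel} constructs $\mu$. Theorem~\ref{thm:2} is proved in Sections~\ref{sec:cone} and~\ref{sec:ext}, Theorem~\ref{thm:3} in Section~\ref{sec:cluster}, and Theorem~\ref{thm:1} in Section~\ref{sec:end}. Appendix~\ref{app:A} contains auxiliary lemmas, and Appendix~\ref{app:B} proves the estimate across a moving hyperplane.

\section{Preliminaries}\label{sec:pre}
Throughout Sections~\ref{sec:pre}--\ref{sec:ext}, $u$ is a fixed bounded solution and $F$ satisfies \eqref{eq:F}. Implicit constants may depend on $d$, $F$, and $u$.

\subsection{Notation}
The Fourier transform is unitary. For $K\subset\R^d$ and an interval $I$, set
\begin{gather*}
 I_j:=[2^j,2^{j+1}],\qquad \Gamma(I,K):=\{(t,x):t\in I,\ x/t\in K\},\\
 \Gamma_j(K):=\Gamma(I_j,K),\qquad\Gamma(K):=\Gamma([1,\infty),K).
\end{gather*}
For a unit vector $e$ and an interval $J$, let $\Sigma_e(J):=\{y:y\cdot e\in J\}$ and $J^h:=J+[-h,h]$. We use the dual spaces
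\[
 Z:=L^q_{t,x}\cap L^a_tL^r_x,\qquad N:=L^{q'}_{t,x}+L^{a'}_tL^{r'}_x .
\]
A norm over a spacetime set, or over a time interval, is the norm of the function extended by zero. We write $\cZ$ and $\cN$ for the $\ell^2$ sums over $j\ge0$ of the norms $Z(I_j)$ and $N(I_j)$. The Strichartz estimate \cite{KT} is
\begin{equation}\label{eq:str}
 \|w\|_{(L^\infty_tL^2_x\cap Z)(I)}\lesssim\|w(t_0)\|_2+\|(i\partial_t+\Delta)w\|_{(N+L^1_tL^2_x)(I)},\qquad t_0\in I .
\end{equation}

Put $L:=-2i\nabla-x/t$. Then
\begin{equation}\label{eq:L}
 L=e^{i|x|^2/4t}(-2i\nabla)e^{-i|x|^2/4t}=-e^{it\Delta}\frac xt\,e^{-it\Delta}.
\end{equation}
For bounded $\chi$, the explicit form of the propagator gives
\begin{equation}\label{eq:free}
 e^{-it\Delta}\chi(x/t)e^{it\Delta}=e^{-i|x|^2/4t}\chi(-2i\nabla)e^{i|x|^2/4t}\longrightarrow\chi(-2i\nabla)
\end{equation}
strongly on $L^2$ as $t\to\infty$. When a cutoff or one of its derivatives multiplies a function of $(t,x)$, it is evaluated at $x/t$. With this convention,
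\begin{equation}\label{eq:cut}
 \begin{gathered}
 (i\partial_t+\Delta)(\chi u)=\chi F(u)+G_\chi,\\
 G_\chi:=\frac it\nabla\chi\cdot Lu+\frac{\Delta\chi}{t^2}u
 =\frac itL\cdot(\nabla\chi\,u)-\frac{\Delta\chi}{t^2}u .
 \end{gathered}
\end{equation}

\subsection{The nonlinear potential}
Write $V_w:=|w|^{4/d}+|w|^p$ and $V:=V_u$. Then $|F(u)|\lesssim V|u|$ and $|\nabla F(u)|\lesssim V|\nabla u|$. By Sobolev embedding, $V\in L^\infty_tL^{r/(r-2)}_x$.

\begin{lemma}\label{lem:pot}
For each $\varepsilon>0$ there is $C_\varepsilon$ such that, whenever $|w|\le|u|$,
\[
 \|V_wg\|_N\le\bigl(\varepsilon+C_\varepsilon\|w\|_{L^q_{t,x}}^{4/d}\bigr)\|g\|_Z .
\]
\end{lemma}
\begin{proof}
H\"older's inequality gives $\||w|^{4/d}g\|_{L^{q'}_{t,x}}\le\|w\|_{L^q_{t,x}}^{4/d}\|g\|_{L^q_{t,x}}$. If $d=1$, then $u$ is bounded, so $|w|^p\lesssim|w|^4$. If $d=2$, the Cauchy--Schwarz inequality in $x$ gives
\begin{equation}\label{eq:d2}
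 \||w|^pg\|_{L^{3/2}_tL^{6/5}_x}\le\|w\|_{L^4_{t,x}}^{4/3}\|w\|_{L^\infty_tL^{3p-4}_x}^{p-4/3}\|g\|_{L^3_tL^6_x}.
\end{equation}
Here $3p-4>2$, and Young's inequality concludes. If $d\ge3$, use
\[
 |w|^p\le\lambda^{p-4/d}|w|^{4/d}+|u|^p\one_{|u|>\lambda}.
\]
By Lemma~\ref{lem:noconc}, the last term is small in $L^\infty_tL^{d/2}_x$ for large $\lambda$. Finally, $L^\infty_tL^{d/2}_x\cdot L^2_tL^r_x\subset L^2_tL^{r'}_x$.
\end{proof}

Let $\varepsilon_0>0$ be small enough for the absorptions in Lemma~\ref{lem:small} and Propositions~\ref{prop:local} and~\ref{prop:ext}. The constants to be absorbed there depend only on $d$ and $F$. By Lemma~\ref{lem:pot} we can fix $\eta_0>0$ such that, for every spacetime set $\Omega$,
\begin{equation}\label{eq:eta0}
 \|u\|_{L^q(\Omega)}\le\eta_0\quad\Longrightarrow\quad\|Vg\|_{N(\Omega)}\le\varepsilon_0\|g\|_{Z(\Omega)} .
\end{equation}

\subsection{Conservation laws}
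Let $\cP:=\mathsf g(|u|)|u|^2-2\int_0^{|u|}\mathsf g(s)s\,ds$, so that $|\cP|\lesssim V|u|^2$. The local conservation laws for mass and momentum hold for bounded solutions, as one sees by mollifying the equation in $x$. They imply the virial identity
\begin{equation}\label{eq:virial}
 \frac{d^2}{dt^2}\int\phi|u|^2=4\int\nabla^2\phi(\nabla u,\nabla\bar u)-\int\Delta^2\phi\,|u|^2+2\int\Delta\phi\,\cP
\end{equation}
for $\phi=\phi(x)\in C_c^\infty$.

We also need the version with weight $tf(x/t)$. Suppose that $f\in C_c^\infty(\R^d)$, or that $f(y)=\varphi(y\cdot e)$ with $\varphi''\in C_c^\infty(\R)$. Then
\[
 \cA_f(t):=\int(f-y\cdot\nabla f)(x/t)\,|u|^2+2\nabla f(x/t)\cdot\operatorname{Im}(\bar u\nabla u)\,dx
\]
is bounded and $C^1$ for $t\ge1$, and
\begin{equation}\label{eq:mor}
 \cA_f'=\frac1t\int\nabla^2f(Lu,\overline{Lu})-\frac1{t^3}\int\Delta^2f\,|u|^2+\frac2t\int\Delta f\,\cP .
\end{equation}
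If $f$ is also bounded, then $\frac d{dt}\bigl(t\int f\,d\mu_t\bigr)=\cA_f$. In particular,
\begin{equation}\label{eq:slow}
 \Bigl|\frac d{dt}\int f\,d\mu_t\Bigr|\le\frac{C_f}t .
\end{equation}
Finally, integrate the mass flux over $[0,t]$ against a fixed cutoff at radius $Rt$. This gives
\begin{equation}\label{eq:tight}
 \mu_t(\{|y|>R\})\le\int_{|x|>Rt/2}|u(0)|^2+\frac CR .
\end{equation}
Hence the family $(\mu_t)_{t\ge1}$ is tight.

\section{Morawetz estimates and the asymptotic velocity}\label{sec:vel}
We first bound the nonlinear term in slabs of small mass. This bound controls the errors in the convexity argument that follows.

\subsection{Slabs of small mass}
\begin{lemma}\label{lem:small}
There is $\delta_0>0$ with the following property. Let $J$ be a closed interval, let $0<h\le1$, and let $I\subset I_j$ be an interval. Suppose that $\mu_t(\Sigma_e(J^h))\le\delta^2\le\delta_0^2$ for all $t\in I$. Then
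\[
 \iint_{\Gamma(I,\Sigma_e(J))}V|u|^2\lesssim\delta^2+\frac{D^2}{h^2}+\frac{4^{-j}}{h^4},\qquad
 D:=\int_I\|e\cdot Lu\|_{L^2(t\Sigma_e(J^h\setminus J))}\frac{dt}t .
\]
The implicit constant does not depend on $e,J,h,I$, or $j$.
\end{lemma}
\begin{proof}
For $0\le\sigma\le h$, let $Y(\sigma)<\infty$ be the integral of $V|u|^2$ over $\Gamma(I,\Sigma_e(J^\sigma))$. Given $\sigma<\sigma'$, choose $0\le\chi\le1$ depending only on $y\cdot e$, equal to $1$ on $\Sigma_e(J^\sigma)$ and supported in $\Sigma_e(J^{\sigma'})$, with $|\nabla^m\chi|\lesssim(\sigma'-\sigma)^{-m}$.

Since $|u|^q\le V|u|^2$, we can cut $I$ into at most $1+\eta_0^{-q}Y(\sigma')$ intervals $I'$ on which $\|u\|_{L^q(\Gamma(I',\Sigma_e(J^{\sigma'})))}\le\eta_0$. Apply \eqref{eq:str} to \eqref{eq:cut} on $I'$, and absorb $\chi F(u)=O(V|\chi u|)$ by \eqref{eq:eta0}. We obtain
\[
 \int_{I'}\!\int V|\chi u|^2\lesssim\|\chi u\|_{Z(I')}^2\lesssim\delta^2+\|G_\chi\|_{L^1_tL^2_x(I')}^2 .
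\]
Summing over $I'$ gives
\[
 Y(\sigma)\le C\delta^2\bigl(1+Y(\sigma')\bigr)+C(\sigma'-\sigma)^{-2}D^2+C(\sigma'-\sigma)^{-4}4^{-j}.
\]
Take $C\delta_0^2\le1/2$ and use Lemma~\ref{lem:iter}.
\end{proof}

\subsection{Convergence of the velocity distribution}
\begin{proposition}\label{prop:vel}
As $t\to\infty$, the measures $\mu_t$ converge weakly to a measure $\mu$ of total mass $M:=M(u)$.
\end{proposition}
\begin{proof}
By tightness and the Cram\'er--Wold theorem, it suffices to treat each one-dimensional projection. After a rotation, let $\nu_t$ be the image of $\mu_t$ under $y\mapsto y_1$. Fix $b_0\in\R$ and $0<h\le1$. Constants in Steps~1--3 may depend on $b_0$ and $h$.

\step1{A penalized maximum}
Let $\varphi$ be the convolution of $|\cdot|$ with an even nonnegative mollifier supported in $[-h,h]$. Thus $\varphi$ is even and convex, $|\varphi'|\le1$, and $\varphi(z)=|z|$ for $|z|\ge h$. Put $f_b(y):=\varphi(y_1-b)$ and $A:=\delta_0^2/(24h)$. Define
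\begin{gather*}
 g_t(b):=\int[\varphi(z-b)-\varphi(z)]\,d\nu_t(z),\qquad\Psi(t):=\int_1^t\cA_{f_0}(s)\,ds,\\
 \Phi_b(t):=tg_t(b)+\Psi(t)-tA(b-b_0)^2,\qquad\Theta(t):=\max_{b\in\R}\Phi_b(t).
\end{gather*}
Since $f_b-f_0$ is bounded, we have $\Phi_b'=\cA_{f_b}-A(b-b_0)^2$ and $\Phi_b''=\cA_{f_b}'$. The function $g_t$ is $M$-Lipschitz. Hence every maximizer satisfies $|b-b_0|\le M/A$, and
\begin{equation}\label{eq:approx}
 0\le\frac{\Theta(t)-\Psi(t)}t-g_t(b_0)\le\frac{M^2}{4A}.
\end{equation}

Let $b$ be a maximizer at time $t$. Comparing it with $b\pm6h$ gives
\[
 g_t(b+6h)+g_t(b-6h)-2g_t(b)\le72Ah^2 .
\]
The corresponding second difference of $\varphi(z-\cdot)$ is nonnegative for all $z$, and it is at least $6h$ when $|z-b|\le3h$. Therefore
\begin{equation}\label{eq:avoid}
 \nu_t([b-3h,b+3h])\le12Ah=\delta_0^2/2 .
\end{equation}

\step2{The error at a maximizer is integrable}
Divide each $I_j$ into $n$ equal subintervals $I$. Consider the finitely many $c\in\frac h2\mathbb Z$ with $|c-b_0|\le M/A+h$. Call a pair $(I,c)$ \emph{good} if $\nu_s([c-2h,c+2h])\le\delta_0^2$ for all $s\in I$.

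Suppose that $b$ is a maximizer at some time $t\in I$ and that $|c-b|\le h/2$. Apply \eqref{eq:slow} to a cutoff equal to $1$ on $[b-5h/2,b+5h/2]$ and supported in $[b-3h,b+3h]$. Its integral against $\nu_s$ varies by at most $C/n$ on $I$. By \eqref{eq:avoid}, the pair $(I,c)$ is good if $n$ is large. We fix such an $n$, independently of $j$.

Let $J_c:=[c-3h/2,c+3h/2]$, which contains the support of $\varphi''(\cdot-b)$. The first term in \eqref{eq:mor} is nonnegative for $f_b$. Hence, at every maximizer and for $t\in I$,
\[
 \Phi_b''(t)\ge-\omega(t),\qquad
 \omega(t):=\frac C{t^3}+\frac Ct\sum_{c:\ (I,c)\text{ good}}\ \int_{x_1/t\in J_c}V|u|^2\,dx .
\]
The norm of $e_1\cdot Lu$ in $L^2(\{|x_1/t-c|\le2h\})$ is bounded. So Lemma~\ref{lem:small} bounds the integral of $V|u|^2$ over $\Gamma(I,\Sigma_{e_1}(J_c))$ by a constant for each good pair. It follows that $\int_{I_j}\omega\lesssim2^{-j}$, and thus $\omega\in L^1(1,\infty)$.

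\step3{Almost convexity}
For $|b-b_0|\le M/A$, the functions $\Phi_b'$ and $\Phi_b''$ are uniformly bounded. Thus $\Theta$ is Lipschitz and $\Theta+Ct^2$ is convex. Consequently $\Theta''$ is a measure with nonnegative singular part. At almost every $t$, its density is the limit of the symmetric second difference quotients of $\Theta$.

If $b$ is a maximizer at time $t$, then $\Theta\ge\Phi_b$ everywhere, with equality at $t$. The density at $t$ is therefore at least $\Phi_b''(t)\ge-\omega(t)$. Hence $\Theta'(t)+\int_1^t\omega$ is nondecreasing and bounded. It follows that $\Theta'(t)$ converges, and so does $\Theta(t)/t$.

\step4{Conclusion}
Use \eqref{eq:approx} for the given $b_0$ and also for $b_0=0$, where $g_t(0)=0$. The function $\Psi$ is the same in both cases. We find
\[
 \limsup_{t\to\infty}g_t(b_0)-\liminf_{t\to\infty}g_t(b_0)\le\frac{M^2}{2A}=\frac{12M^2h}{\delta_0^2}.
\]
Moreover, $g_t(b)$ differs from $\gamma_t(b):=\int(|z-b|-|z|)\,d\nu_t(z)$ by at most $2Mh$. Letting $h\to0$ shows that $\gamma_t(b)$ converges for every $b$. Since $|\gamma_t(b)|\le M|b|$ and $\partial_b^2\gamma_t=2\nu_t$, the measures $\nu_t$ converge as distributions. By tightness they converge weakly.
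\end{proof}

\begin{corollary}[Propagation estimate]\label{cor:prop}
Let $J$ be a closed interval, possibly unbounded, with $\mu(\Sigma_e(J))<\delta_0^2$. Then, for every compact interval $J'\subset J$,
\begin{equation}\label{eq:prop}
 \int_1^\infty\|e\cdot Lu\|_{L^2(t\Sigma_e(J'))}^2\frac{dt}t<\infty .
\end{equation}
Moreover,
\begin{equation}\label{eq:window}
 \limsup_{j\to\infty}\|u\|_{L^q(\Gamma_j(\Sigma_e(J)))}^q\lesssim\mu(\Sigma_e(J)).
\end{equation}
\end{corollary}
\begin{proof}
For small $h$ we have $\mu(\Sigma_e(J^{3h}))<\delta_0^2$. This set is closed, so the same bound holds for $\mu_t$ at large times. By Lemma~\ref{lem:small}, the integrals of $V|u|^2$ over $\Gamma_j(\Sigma_e(J^{2h}))$ are bounded in $j$.

Given a compact interval $J'\subset J^h$, choose $\varphi$ with $\varphi''\ge\one_{J'}$ and with $\varphi''$ compactly supported in $J^{2h}$. For $f=\varphi(y\cdot e)$, the last two terms in \eqref{eq:mor} are integrable on $[1,\infty)$. Since $\cA_f$ is bounded, \eqref{eq:prop} holds for $J'$.

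In particular, the quantity $D$ of Lemma~\ref{lem:small}, formed with $J$, $h$, and $I=I_j$, tends to zero. The left side of \eqref{eq:window} is thus $O(\mu(\Sigma_e(J^h)))$, uniformly in $h$. Let $h\to0$.
\end{proof}

\section{Spacetime estimates in cones}\label{sec:cone}
We now pass from estimates on single dyadic intervals to scattering in cones. Call a closed ball $K$ \emph{regular} if
\begin{gather}
 \int_1^\infty\|Lu\|_{L^2(tK)}^2\frac{dt}t<\infty,\tag{R1}\label{R1}\\
 \limsup_{j\to\infty}\|u\|_{L^q(\Gamma_j(K))}<\eta_0 .\tag{R2}\label{R2}
\end{gather}
Define $\Lambda$ to be the set of points that are not the center of any regular ball.

\begin{lemma}\label{lem:finite}
There is $\delta_1>0$ such that $\mu(\{v\})\ge\delta_1^2$ for all $v\in\Lambda$. In particular, $\Lambda$ is finite.
\end{lemma}
\begin{proof}
Choose $\delta_1\le\delta_0$ so that the bound in \eqref{eq:window} is less than $\eta_0^q$ when $\mu(\Sigma_e(J))<\delta_1^2$. Suppose that $\mu(\{v\})<\delta_1^2$. By Fubini's theorem, for almost every $e$ the hyperplane through $v$ normal to $e$ has measure $\mu(\{v\})$. Choose a basis consisting of such directions. Around each of the $d$ hyperplanes, choose a slab of measure less than $\delta_1^2$. By Corollary~\ref{cor:prop}, a ball centered at $v$ and contained in all these slabs is regular.
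\end{proof}

\subsection{An estimate from the future}
Fix $c_d$ so large that a cutoff between two concentric balls, whose radii differ by $h$, can be chosen with $|\nabla^m\chi|\le c_dh^{-m}$ for $m\le3$. Let $\kappa\in(0,1]$ be the exponent in Lemma~\ref{lem:dyadic}.

\begin{lemma}\label{lem:key}
Let the closed ball $K$ satisfy \eqref{R1}. Let $\chi$ be smooth and supported in $K$, with $|\nabla^m\chi|\le c_dh^{-m}$ for $0\le m\le3$ and some $h\le1$. Put
\[
 w:=\chi u,\qquad n_k:=\|F(u)\|_{N(\Gamma_k(\supp\chi))},
\]
and assume that $\sup_kn_k<\infty$. Then there are times $t_j\in I_j$ and a sequence $\alpha$ with $\|\alpha\|_{\ell^2}\le C_Kh^{-2}$ such that, for $j\ge1$,
\begin{equation}\label{eq:key}
 \|e^{i(t-t_j)\Delta}w(t_j)\|_{Z(I_{j-1}\cup I_j)}\le\alpha_j+C_1\sum_{k\ge j}2^{-\kappa(k-j)}n_k .
\end{equation}
Here $C_1$ depends only on $d$. If $(n_k)\in\ell^2$, then $e^{-it\Delta}w(t)$ converges in $L^2$.
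\end{lemma}
\begin{proof}
Set
\[
 \ell_k:=2^{-k}+\Bigl(\int_{I_k}\|Lu\|_{L^2(tK)}^2\frac{dt}t\Bigr)^{1/2},
\]
so that $(\ell_k)\in\ell^2$. Choose $t_j\in I_j$ with $\|Lu(t_j)\|_{L^2(t_jK)}\le2\ell_j$. By \eqref{eq:cut},
\begin{equation}\label{eq:Gbd}
 \|G_\chi\|_{L^1_tL^2_x(I_k)}\lesssim h^{-2}\ell_k,\qquad\|G_{\nabla\chi}\|_{L^1_tL^2_x(I_k)}\lesssim h^{-3}\ell_k .
\end{equation}

\step1{A corrected profile}
Write $f_\psi(t):=e^{-it\Delta}(\psi u(t))$. By \eqref{eq:L} and the second formula for $G_\chi$,
\[
 \partial_tf_\chi=-ie^{-it\Delta}\chi F(u)-\frac x{t^2}\cdot f_{\nabla\chi}+\frac i{t^2}f_{\Delta\chi}.
\]
The middle term cancels in the derivative of $g:=f_\chi-\frac xt\cdot f_{\nabla\chi}$. Indeed, as distributions,
\begin{equation}\label{eq:g}
 \partial_tg=-ie^{-it\Delta}\chi F(u)+\frac i{t^2}f_{\Delta\chi}
 +\frac{ix}t\cdot e^{-it\Delta}\bigl(\nabla\chi\,F(u)+G_{\nabla\chi}\bigr).
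\end{equation}
Fix $\theta\in C_c^\infty(\R^d;[0,1])$ equal to $1$ on the unit ball, and put $\theta_j(x):=\theta(x/(h2^j))$. Multiply \eqref{eq:g} by $\theta_j$ and integrate over $[t_j,T]$. The result is
\begin{equation}\label{eq:rep}
 f_\chi(t_j)=\theta_jf_\chi(T)+i\theta_j\int_{t_j}^Te^{-is\Delta}\chi F(u)\,ds+\rho_{j,T},
\end{equation}
where
\begin{align*}
 \rho_{j,T}={}&(1-\theta_j)f_\chi(t_j)+\theta_j\frac x{t_j}\cdot f_{\nabla\chi}(t_j)-\theta_j\frac xT\cdot f_{\nabla\chi}(T)\\
 &-i\theta_j\int_{t_j}^Tf_{\Delta\chi}\frac{ds}{s^2}
 -i\theta_jx\cdot\int_{t_j}^Te^{-is\Delta}\bigl(\nabla\chi\,F(u)+G_{\nabla\chi}\bigr)\frac{ds}s .
\end{align*}

We estimate these five terms in $L^2$. By \eqref{eq:L}, the first two are bounded by
\[
 Ch^{-1}\|L(\chi u)(t_j)\|_2+\|L\cdot(\nabla\chi\,u)(t_j)\|_2\lesssim h^{-2}\ell_j .
\]
The third tends to zero as $T\to\infty$, and the fourth is $O(h^{-2}2^{-j})$. In the last term we have $|\theta_jx|\lesssim h2^j$. The dual Strichartz estimate and \eqref{eq:Gbd} bound the contribution of $I_k$ by $Ch2^{j-k}(h^{-1}n_k+h^{-3}\ell_k)$. Altogether,
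\begin{equation}\label{eq:rho}
 \limsup_{T\to\infty}\|\rho_{j,T}\|_2\le\sum_{k\ge j}2^{j-k}\bigl(Ch^{-2}\ell_k+C'n_k\bigr),
\end{equation}
where $C'$ depends only on $d$.

\step2{Passage to the limit}
The function $\theta_j$ is a superposition of modulations with total weight $O(\|\widehat\theta\|_1)$. A modulation of $\phi$ translates $|e^{it\Delta}\phi|$ in space at each time. Hence, for every interval $I$,
\[
 \|e^{it\Delta}(\theta_j\phi)\|_{Z(I)}\lesssim\|e^{it\Delta}\phi\|_{Z(I)} .
\]
Let $T\to\infty$ in \eqref{eq:rep} along a sequence for which $f_\chi(T)\rightharpoonup f_\infty$ in $L^2$. Weak lower semicontinuity, \eqref{eq:rho}, and Lemma~\ref{lem:dyadic} give \eqref{eq:key} with
\[
 \alpha_j:=C\|e^{it\Delta}f_\infty\|_{Z(I_{j-1}\cup I_j)}+Ch^{-2}\sum_{k\ge j}2^{j-k}\ell_k .
\]
The $\ell^2$ bound on $\alpha$ follows from \eqref{eq:l2} and Young's inequality.

Now suppose that $(n_k)\in\ell^2$. Then \eqref{eq:rep}, \eqref{eq:rho}, and \eqref{eq:l2} give $\|f_\chi(t_j)-\theta_jf_\infty\|_2\to0$. Also
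\[
 \sup_{t\in I_j}\|f_\chi(t)-f_\chi(t_j)\|_2\lesssim n_j+h^{-2}\ell_j\to0 .
\]
Hence $f_\chi(t)\to f_\infty$.
\end{proof}

\subsection{Scattering in regular cones}
\begin{proposition}\label{prop:local}
Let $K$ be a regular ball. For every compact subset $K'$ of its interior,
\[
 \|u\|_{\cZ(\Gamma(K'))}+\|Vu\|_{\cN(\Gamma(K'))}<\infty .
\]
If $\chi$ is smooth and supported in the interior of $K$, then $e^{-it\Delta}(\chi u(t))$ converges in $L^2$.
\end{proposition}
\begin{proof}
Let $B_\sigma$ be the closed ball of radius $\sigma$ concentric with $K$. Fix radii $\sigma_0<\sigma_1\le\sigma_0+1$ such that $K'\subset B_{\sigma_0}$ and $B_{\sigma_1}$ lies in the interior of $K$. Put $b_j(\sigma):=\|u\|_{Z(\Gamma_j(B_\sigma))}$.

By \eqref{R2}, the estimate \eqref{eq:eta0} applies on $\Gamma_j(K)$ for all $j\ge j_0$, with some $j_0\ge1$. Take a cutoff that equals $1$ on $B_{\sigma_1}$ and is supported in $K$. Applying \eqref{eq:str} to \eqref{eq:cut} on $I_j$ and absorbing the nonlinear term, we get $\sup_jb_j(\sigma_1)<\infty$.

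Let $\sigma_0\le\sigma<\sigma'\le\sigma_1$ and $h:=\sigma'-\sigma$. Let $\chi$ be a cutoff between $B_\sigma$ and $B_{\sigma'}$. Then $n_k\lesssim\varepsilon_0b_k(\sigma')$ for $k\ge j_0$, so Lemma~\ref{lem:key} applies. Duhamel's formula from time $t_j$, together with \eqref{eq:key} and \eqref{eq:Gbd}, gives
\[
 b_j(\sigma)\le\alpha_j+Ch^{-2}\ell_j+C_2\varepsilon_0\sum_{k\ge j}2^{-\kappa(k-j)}b_k(\sigma')\qquad(j\ge j_0).
\]
The constant $C_2$ depends only on $d$ and $F$.

For $0<\gamma\le\kappa/2$, the quantity $Y_\gamma(\sigma):=\|2^{-\gamma j}b_j(\sigma)\|_{\ell^2(j\ge j_0)}$ is bounded on $[\sigma_0,\sigma_1]$. Since $\varepsilon_0$ is small, Young's inequality gives
\[
 Y_\gamma(\sigma)\le\tfrac12Y_\gamma(\sigma')+C_K(\sigma'-\sigma)^{-2}.
\]
By Lemma~\ref{lem:iter}, $Y_\gamma(\sigma_0)$ is bounded independently of $\gamma$. Letting $\gamma\to0$ gives the $\cZ$ bound, and \eqref{eq:eta0} gives the $\cN$ bound. The last assertion now follows from Lemma~\ref{lem:key}.
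\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}\textup{(i)} and \textup{(ii)}]
Let $\chi\in C_c^\infty(\R^d\setminus\Lambda)$ be real. By Proposition~\ref{prop:local} and a partition of unity, $e^{-it\Delta}(\chi u(t))$ converges in $L^2$. Let $u_+\in H^1$ be any weak limit point of $e^{-it\Delta}u(t)$. By \eqref{eq:free}, the strong limit equals $\chi(-2i\nabla)u_+$.

As $\chi$ varies, this determines $\widehat{u_+}$ almost everywhere. So $u_+$ is the weak limit of the whole family. Using \eqref{eq:free} again, we get $\|\chi(u-e^{it\Delta}u_+)\|_2\to0$. Together with \eqref{eq:tight}, this proves (ii).

It also shows that $\mu=2^{-d}|\widehat{u_+}(y/2)|^2dy$ outside $\Lambda$. Thus (i) holds with $m_v:=\mu(\{v\})$, which is positive by Lemma~\ref{lem:finite}.
\end{proof}

\section{Exterior kinetic energy}\label{sec:ext}
The commutator $G_\chi$ costs one derivative, so the previous section does not apply to $\nabla u$. In a halfspace the commutator can be avoided altogether.

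Fix a smooth monotone function $\zeta$ with $\zeta=0$ on $(-\infty,1/3]$ and $\zeta=1$ on $[2/3,\infty)$. For $\alpha<\beta$ with $h:=\beta-\alpha\le1$, define
\[
 P^+:=\zeta\Bigl(\frac{-2i\partial_1-\alpha}h\Bigr),\qquad P^-:=1-P^+ .
\]
The symbols have total variation $1$ in $\xi_1$. Hence $P^\pm$ are bounded on $L^s(\R^d)$ for $1<s<\infty$, uniformly in $\alpha$ and $\beta$.

\begin{lemma}\label{lem:cross}
Let $H(s,x)$ vanish for $x_1>\alpha s$, and assume that $\|H\|_{L^{a'}_tL^{r'}_x([k,k+1])}\le1$ for all $k\ge1$. For $1\le T_0\le t\le T$, put
\[
 C^+(t):=\one_{x_1\ge\beta t}\int_t^Te^{i(t-s)\Delta}P^+H\,ds,\qquad
 C^-(t):=\one_{x_1\ge\beta t}\int_{T_0}^te^{i(t-s)\Delta}P^-H\,ds .
\]
Then, uniformly in $T_0$ and $T$,
\[
 \|C^\pm\|_{(L^\infty_tL^2_x\cap Z)(I_j\cap[T_0,T])}\lesssim h^{-9}2^{-j}.
\]
\end{lemma}

The proof is in Appendix~\ref{app:B}.

\begin{proposition}\label{prop:ext}
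Let $\Pi$ be a closed halfspace disjoint from $\Lambda$. Then $u$ and $\nabla u$ belong to $\cZ(\Gamma(\Pi))$, and $\|u(t)-e^{it\Delta}u_+\|_{H^1(t\Pi)}\to0$.
\end{proposition}
\begin{proof}
Write $\Pi_\beta:=\{y_1\ge\beta\}$. After a rotation, $\Pi=\Pi_b$. Choose $b-1<b_0<b_1<b$ with $\Pi_{b_0}\cap\Lambda=\varnothing$.

\step1{Smallness of the potential}
Cover $\Pi_{b_0}$ by the compact set $\Pi_{b_0}\cap[-R,R]^d$ and the $2d$ halfspaces $\{\pm y_i\ge R\}$. Apply Proposition~\ref{prop:local} on the compact set and \eqref{eq:window} on the halfspaces, and then let $R\to\infty$. We obtain $\|u\|_{L^q(\Gamma_j(\Pi_{b_0}))}\to0$. Fix $T_0=2^{j_0}$ such that this norm is at most $\eta_0$ for $j\ge j_0$.

\step2{The spacetime bound}
Let $g$ be $u$ or one of its first derivatives, and put $H:=(i\partial_t+\Delta)g$. Then $|H|\lesssim V|g|$. By \eqref{eq:bounded} and $V\in L^\infty_tL^{r/(r-2)}_x$, the function $H$ is uniformly bounded in $L^{a'}_tL^{r'}_x$ on unit time intervals.

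For $b_0\le\alpha<\beta\le b$, let $H^{\rm e}:=\one_{x_1>\alpha s}H$, and form $C^\pm$ from $H-H^{\rm e}$. Use Duhamel's formula from time $T$ for $P^+g$ and from time $T_0$ for $P^-g$. For $T_0\le t\le T$ and $x_1\ge\beta t$, this gives
\begin{equation}\label{eq:inout}
\begin{aligned}
 g(t)={}&e^{i(t-T)\Delta}P^+g(T)+e^{i(t-T_0)\Delta}P^-g(T_0)+iC^+-iC^-\\
 &+i\int_t^Te^{i(t-s)\Delta}P^+H^{\rm e}\,ds-i\int_{T_0}^te^{i(t-s)\Delta}P^-H^{\rm e}\,ds .
\end{aligned}
\end{equation}
Let $Y(\beta):=\|g\|_{\cZ(\Gamma([T_0,T],\Pi_\beta))}$, which is bounded in $\beta$ for each fixed $T$. By \eqref{eq:l2}, \eqref{eq:eta0}, and Lemma~\ref{lem:cross},
\[
 Y(\beta)\le\tfrac12Y(\alpha)+C(\beta-\alpha)^{-9}.
\]
Lemma~\ref{lem:iter}, applied to $\sigma\mapsto Y(b_1-\sigma)$, bounds $Y(b_1)$ uniformly in $T$. Thus $g\in\cZ(\Gamma(\Pi_{b_1}))$.

\step3{Convergence}
Take $\alpha=b_1$ and $\beta=b$. By Step~2 and \eqref{eq:eta0}, $H^{\rm e}\in\cN$. Let $g_+$ be the weak limit of $e^{-it\Delta}g(t)$, and put
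\[
 g_0:=e^{-iT_0\Delta}g(T_0)-i\int_{T_0}^\infty e^{-is\Delta}H^{\rm e}\,ds\in L^2 .
\]
For fixed $t$, let $T\to\infty$ in \eqref{eq:inout}, weakly in $L^2(t\Pi)$. By \eqref{eq:l2} and Lemma~\ref{lem:cross},
\[
 \|g(t)-e^{it\Delta}g_+-e^{it\Delta}P^-(g_0-g_+)\|_{L^2(t\Pi)}\lesssim\|H^{\rm e}\|_{\cN([t,\infty))}+h^{-9}t^{-1}.
\]
The right side tends to zero. The symbol of $P^-$ vanishes for $2\xi_1\ge b$. So \eqref{eq:free} shows that $e^{it\Delta}P^-(g_0-g_+)\to0$ in $L^2(t\Pi)$.
\end{proof}

This proves Theorem~\ref{thm:2}(iii). If $\Lambda=\varnothing$, apply the proposition to $\{y_1\ge0\}$ and $\{y_1\le0\}$. We obtain scattering in $H^1$, and also $u\in\cZ\subset L^q_{t,x}$. Conversely, scattering implies $M(u)=M(u_+)$, so $\Lambda=\varnothing$ by (i). The proof of Theorem~\ref{thm:2} is complete.

\section{Mass and energy of the clusters}\label{sec:cluster}
From now on, $u$ solves \eqref{eq:nls}. In this case
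\[
 2d\,\cP=-\tfrac8q|u|^q+\tfrac{2dp}{p+2}|u|^{p+2}.
\]

\subsection{The lower bound on the mass}
\begin{proposition}\label{prop:mass}
Every $v\in\Lambda$ satisfies $m_v\ge m_Q$.
\end{proposition}
\begin{proof}
Suppose that $m_v<m_Q$. Choose a closed ball $K$ centered at $v$, and a number $m$, such that $K\cap\Lambda=\{v\}$ and $\mu(K)<m<m_Q$. We shall show that $K$ is regular, which contradicts $v\in\Lambda$.

Let $K'$ be the concentric open ball of half the radius, and let $S:=K\setminus K'$. Choose a cutoff $0\le\chi\le1$ that equals $1$ on $K'$ and is supported in $K$. Put $w:=\chi u$. Then $M(w(t))\le m$ for large $t$.

The shell $S$ is compact and disjoint from $\Lambda$. So \eqref{R1} holds with $S$ in place of $K$. By Proposition~\ref{prop:local}, $Vu\in\cN(\Gamma(S))$ and $V|u|^2\in L^1(\Gamma(S))$. Consequently,
\begin{equation}\label{eq:w}
 (i\partial_t+\Delta)w=F(w)+\mathcal E,\qquad\|\mathcal E\|_{(N+L^1_tL^2_x)(I_j)}\to0 .
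\end{equation}
Here $\mathcal E=G_\chi+\chi F(u)-F(w)$ is supported in $\Gamma(S)$.

\step1{The propagation estimate in $K$}
Use \eqref{eq:mor} with $f(y)=\frac12|y-v|^2\chi(y)$. All contributions from $S$ are integrable in time. Dropping the defocusing term, we find that for some $\omega\in L^1(1,\infty)$,
\[
 \cA_f'\ge\frac1t\Bigl(\|Lw\|_2^2-\frac8q\|w\|_q^q\Bigr)-\omega(t).
\]
By \eqref{eq:L} and \eqref{eq:GN}, applied to $e^{-i|x|^2/4t}\phi$,
\begin{equation}\label{eq:coer}
 \|L\phi\|_2^2-\frac8q\|\phi\|_q^q\ge\bigl(1-(m/m_Q)^{2/d}\bigr)\|L\phi\|_2^2\qquad\text{if }M(\phi)\le m .
\end{equation}
Since $\cA_f$ is bounded, $\int_1^\infty\|Lw\|_2^2\,dt/t<\infty$. Thus $K$ satisfies \eqref{R1}.

\step2{Comparison with the mass-critical equation}
Choose $s_j\in I_j$ with $\|Lw(s_j)\|_2\to0$. For large $j$, let $U_j$ solve \eqref{eq:mc} with $U_j(s_j)=w(s_j)$. By Lemma~\ref{lem:dodson}, $\sup_j\|U_j\|_{Z(\R)}<\infty$.

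The data $w(s_j)$ lie in $H^1$ and have compact support. The pseudoconformal law \cite[Chapter~7]{Caz} therefore applies, and it states that
\[
 t^2\Bigl(\|LU_j\|_2^2-\frac8q\|U_j\|_q^q\Bigr)
\]
is constant. With \eqref{eq:coer}, this gives $\sup_{t\ge s_j}\|LU_j(t)\|_2\to0$. Apply the Gagliardo--Nirenberg and Sobolev inequalities to $e^{-i|x|^2/4t}U_j$. We get $\sup_{t\ge s_j}\|U_j(t)\|_\lambda\to0$, where $\lambda=\infty$, $3p-4$, or $pd/2$ according as $d=1$, $d=2$, or $d\ge3$. The H\"older estimates in the proof of Lemma~\ref{lem:pot} now yield
\[
 \||U_j|^{p+1}\|_{N([s_j,\infty))}\to0 .
\]

Put $z:=w-U_j$, so that $z(s_j)=0$. Since $|w|^{p+1}\lesssim|w|^p|z|+|U_j|^{p+1}$, we have
\[
 |(i\partial_t+\Delta)z-\mathcal E|\lesssim\bigl(V_w+|U_j|^{4/d}\bigr)|z|+|U_j|^{p+1}.
\]
On any interval, Lemma~\ref{lem:pot} bounds the $N$ norm of the first term on the right by
\[
 \bigl(\varepsilon+C_\varepsilon(\|U_j\|_{L^q_{t,x}}+\|z\|_Z)^{4/d}\bigr)\|z\|_Z .
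\]
Fix $\varepsilon$ small, and fix an integer $n\ge1$. Divide $[s_j,2^{j+n+1}]$ into a bounded number of intervals on which $C_\varepsilon\|U_j\|_{L^q_{t,x}}^{4/d}\le\varepsilon$. Use \eqref{eq:str}, \eqref{eq:w}, and a continuity argument on these intervals in succession. This gives $\|z\|_{Z([s_j,2^{j+n+1}])}\to0$ as $j\to\infty$.

Let $\beta_k:=\|w\|_{Z(I_k)}$. Since $a\le q$, we conclude that
\[
 \limsup_{j\to\infty}\sum_{k=j+1}^{j+n}\beta_k^q\le C,
\]
with $C$ independent of $n$. In particular, $(\beta_k)$ is bounded. By the pigeonhole principle, for all $\eta>0$ and $n\ge1$ there are arbitrarily large $j$ such that
\begin{equation}\label{eq:block}
 \beta_j,\dots,\beta_{j+n}\le\eta .
\end{equation}

\step3{Backward induction}
In the notation of Lemma~\ref{lem:key},
\[
 n_k\le C(\varepsilon+C_\varepsilon\beta_k^{4/d})\beta_k+o(1)\qquad(k\to\infty),
\]
where the error comes from $S$. So $(n_k)$ is bounded, and that lemma applies. Fix $\varepsilon$ small, and let $\eta>0$ satisfy $C_\varepsilon\eta^{4/d}\le\varepsilon$. If \eqref{eq:block} holds, then \eqref{eq:key} gives
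\[
 \|e^{i(t-t_j)\Delta}w(t_j)\|_{Z(I_{j-1}\cup I_j)}\le C\varepsilon\eta+C2^{-\kappa n}+o(1)\qquad(j\to\infty).
\]
This is at most $\eta/4$ if $n$ is large and $j\ge j_*(\eta)$.

Let $X(s):=\|w\|_{Z([s,t_j])}$ for $2^{j-1}\le s\le t_j$. Increasing $j_*$ if necessary, we deduce from \eqref{eq:w} that
\[
 X\le\tfrac38\eta+C(\varepsilon+C_\varepsilon X^{4/d})X .
\]
Thus $X\le\eta$ implies $X\le\eta/2$. By continuity, $\beta_{j-1}\le X(2^{j-1})\le\eta$. Hence \eqref{eq:block} for $j\ge j_*$ implies \eqref{eq:block} for $j-1$.

Since \eqref{eq:block} holds for arbitrarily large $j$, we get $\beta_k\le\eta$ for all $k\ge j_*$. As $\eta$ is arbitrarily small, $\beta_k\to0$. Together with the bound on $\Gamma(S)$, this gives \eqref{R2}. So $K$ is regular.
\end{proof}

\subsection{The energy identity}
\begin{proof}[Proof of \eqref{eq:energy}]
Let $\phi\in C_c^\infty$ satisfy $0\le\phi(y)\le|y|^2$, with equality on the right for $|y|\le1$. For $R,T\ge1$, put
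\[
 \mathcal V(t):=\int(RT)^2\phi\Bigl(\frac x{RT}\Bigr)|u(t)|^2\,dx,\qquad c_0:=\frac{4(dp-4)}{p+2}.
\]
By \eqref{eq:virial},
\[
 \mathcal V''=16E+c_0\|u\|_{p+2}^{p+2}+O\Bigl(\int_{|x|>RT}\bigl(|\nabla u|^2+V|u|^2\bigr)+(RT)^{-2}\Bigr).
\]
For large $R$, the set $\{|y|>R\}$ is covered by $2d$ closed halfspaces disjoint from $\Lambda$. So Theorem~\ref{thm:2}(iii) and \eqref{eq:free} give
\[
 \epsilon_R:=\limsup_{t\to\infty}\|u(t)\|_{H^1(|x|>Rt)}^2\longrightarrow0\qquad(R\to\infty).
\]
For $t\le T$ we have $\{|x|>RT\}\subset\{|x|>Rt\}$. By Sobolev embedding outside a ball, the average of the error term over $[0,T]$ is $O(\epsilon_R)+o(1)$ as $T\to\infty$. Dominated convergence gives $\mathcal V(0)=o(T^2)$ and $\mathcal V'(0)=o(T)$.

Set $W(T):=\int_0^T(T-t)\|u(t)\|_{p+2}^{p+2}\,dt$. Integrating twice and dividing by $T^2$, we obtain
\[
 \int R^2\phi(y/R)\,d\mu=8E+c_0\frac{W(T)}{T^2}+O(\epsilon_R)+o(1)\qquad(T\to\infty).
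\]
As $R\to\infty$, the left side tends to $\int|y|^2d\mu=4\|\nabla u_+\|_2^2+\sum_vm_v|v|^2$. Hence $W(T)/T^2$ has a limit $\lambda$, and $\int|y|^2d\mu=8E+c_0\lambda$. Since $W$ is convex, $W'(T)/T\to2\lambda$. This is \eqref{eq:energy}.
\end{proof}

\section{Proof of Theorem~\ref{thm:1}}\label{sec:end}
Let $M(u)\le m_Q$, and suppose that $\Lambda\ne\varnothing$. By Theorem~\ref{thm:2}(i) and Proposition~\ref{prop:mass}, we have $M(u)=m_Q$ and $\mu=m_Q\delta_v$ for some $v$.

The Galilean boost with $\xi=-v/2$ translates each $\mu_t$ by $-v$. The boosted solution $\tilde u$ therefore has limit measure $m_Q\delta_0$, and its radiation $\tilde u_+$ is zero. Since $dp>4$, the identity \eqref{eq:energy} gives $E(\tilde u)\le0$. On the other hand, \eqref{eq:GN} gives
\[
 E(\tilde u)\ge\frac1{p+2}\|\tilde u(0)\|_{p+2}^{p+2}>0 .
\]
This contradiction shows that $\Lambda=\varnothing$. By Theorem~\ref{thm:2}, $u$ scatters forward and has finite forward $L^q_{t,x}$ norm. The same argument for $\overline{u(-t,x)}$ handles negative times.

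Now let $m>m_Q$, put $c:=(m/m_Q)^{1/2}$, and take $u_0:=c\lambda^{-d/2}Q(x/\lambda)$. Equality holds for $Q$ in \eqref{eq:GN}, so
\[
 E(u_0)=\tfrac12(c^2-c^q)\|\nabla Q\|_2^2\,\lambda^{-2}+O(\lambda^{-dp/2})<0
\]
for large $\lambda$. A solution that scatters in $H^1$ has energy $\frac12\|\nabla u_+\|_2^2\ge0$. Hence this solution does not scatter, which completes the proof of Theorem~\ref{thm:1}.

The same solution has an atom with $m_Q\le m_v\le m$. Since $m>m_Q$ is arbitrary, the constant in Theorem~\ref{thm:3} is optimal. This completes the proof of that theorem as well.\qed

\appendix
\section{Analytic tools}\label{app:A}
The first lemma is the standard iteration lemma of \cite{GG}.

\begin{lemma}\label{lem:iter}
Let $Y\ge0$ be bounded on $[0,h]$. Suppose that, for all $\sigma<\sigma'$,
\[
 Y(\sigma)\le\tfrac12Y(\sigma')+\sum_iA_i(\sigma'-\sigma)^{-n_i},
\]
where the sum is finite and $A_i,n_i\ge0$. Then $Y(0)\le C\sum_iA_ih^{-n_i}$, where $C$ depends only on $\max_in_i$.
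\end{lemma}
\begin{proof}
Iterate along $\sigma_k=h(1-\lambda^k)$, where $\lambda<1$ satisfies $\lambda^{n_i}>1/2$ for all $i$.
\end{proof}

\begin{lemma}\label{lem:dyadic}
There is $\kappa=\kappa(d)\in(0,1]$ such that, for all $j,k\ge0$ and $t_0\in[1,\infty]$,
\begin{equation}\label{eq:off}
 \Bigl\|\int_{t_0}^te^{i(t-s)\Delta}\one_{I_k}H\,ds\Bigr\|_{Z(I_j)}\lesssim2^{-\kappa|j-k|}\|H\|_{N(I_k)} .
\end{equation}
The same bound holds for the integral over any fixed subinterval of $I_k$. Moreover,
\begin{equation}\label{eq:l2}
 \|e^{it\Delta}f\|_\cZ\lesssim\|f\|_2,\qquad
 \Bigl\|\int_1^\infty e^{-is\Delta}H\,ds\Bigr\|_2+\Bigl\|\int_{t_0}^te^{i(t-s)\Delta}H\,ds\Bigr\|_\cZ\lesssim\|H\|_\cN .
\end{equation}
\end{lemma}
\begin{proof}
For $|j-k|\le1$, use the Strichartz estimates. For $|j-k|\ge2$, the domain of integration does not depend on $t\in I_j$, and $|t-s|\sim2^{\max(j,k)}$. The dispersive bound $\|e^{it\Delta}\|_{L^{r'}\to L^r}\lesssim|t|^{-2/a}$ and H\"older's inequality give the factor $2^{-|j-k|/a}$ from $L^{a'}_tL^{r'}_x$ to $L^a_tL^r_x$.

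Interpolating with the $L^\infty_tL^2_x$ bound gives decay from $L^{a'}_tL^{r'}_x$ to $L^q_{t,x}$. Duality gives decay from $L^{q'}_{t,x}$ to $L^a_tL^r_x$, and one more interpolation gives it from $L^{q'}_{t,x}$ to $L^q_{t,x}$. This proves \eqref{eq:off}. Young's inequality for sequences and the $TT^*$ argument then give \eqref{eq:l2}.
\end{proof}

\begin{lemma}[\cite{D,TVZ2}]\label{lem:dodson}
Let $d\ge1$ and $m<m_Q$. Every solution of \eqref{eq:mc} of mass at most $m$ is global and satisfies $\|U\|_{Z(\R)}\le C(m)$.
\end{lemma}
Dodson \cite{D} proves that the $L^q_{t,x}$ norm is finite below mass $m_Q$. By \cite{TVZ2}, failure of a uniform bound at mass $m$ would produce a solution of mass at most $m$ with infinite norm. The $Z$ bound then follows from \eqref{eq:str}.

\begin{lemma}[Absence of concentration]\label{lem:noconc}
If $d\ge3$ and $u$ is a bounded solution, then
\[
 \lim_{\lambda\to\infty}\ \sup_{t\ge0}\int_{|u(t)|>\lambda}|u(t)|^{pd/2}\,dx=0 .
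\]
\end{lemma}
\begin{proof}
If $p<4/(d-2)$, then $pd/2<r$, and Chebyshev's inequality suffices. Let $p=4/(d-2)$, so that $pd/2=r$. Times $t\le1$ are handled by continuity in $H^1$.

Let $(q_*,r_*):=\bigl(\frac{2(d+2)}{d-2},\frac{2d(d+2)}{d^2+4}\bigr)$. This pair is admissible, $\dot W^{1,r_*}\subset L^{q_*}$, and $q_*>r$. Put
\[
 \|g\|_{X(I)}:=\|\nabla g\|_{(L^q_{t,x}\cap L^{q_*}_tL^{r_*}_x)(I)} .
\]
H\"older's inequality gives
\begin{equation}\label{eq:X}
 \|\nabla F(u)\|_{L^{q'}_{t,x}(I)}\lesssim\bigl(|I|^{2/(d+2)}+\|u\|_{X(I)}^p\bigr)\|u\|_{X(I)} .
\end{equation}
By \eqref{eq:bounded}, this is uniformly bounded on unit intervals.

\step1{The distant past}
Define $\rho$ by $1/\rho'=2/d+1/q$. Then $r<\rho<\infty$, and
\[
 d\Bigl(\frac12-\frac1\rho\Bigr)=2-\frac d{d+2}\in(1,2).
\]
Since $V\in L^\infty_tL^{d/2}_x$, the function $\nabla F(u)$ is uniformly bounded in $L^1_tL^{\rho'}_x$ on unit intervals. Let $0<\sigma\le1$ and $0\le s\le t-\sigma$. The dispersive estimate gives
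\begin{equation}\label{eq:past}
 \bigl\|\nabla\bigl(e^{i(t-s)\Delta}u(s)-e^{it\Delta}u(0)\bigr)\bigr\|_{L^\beta_x}\lesssim\sigma^{-2}
\end{equation}
for $\beta=\rho$. The case $\beta=2$ is immediate, so \eqref{eq:past} holds for $2\le\beta\le\rho$.

\step2{The recent past}
Let $\varepsilon>0$ be small. Choose $\sigma_0\le\varepsilon$ such that $\|e^{it\Delta}u(0)\|_{X(I)}\le\varepsilon$ whenever $|I|\le\sigma_0$. Then choose $\sigma_{i+1}\le\sigma_i/2$ successively, with $\sigma_{i+1}^{1/q_*}\sigma_i^{-2}\le\varepsilon$. By the pigeonhole principle there is $n=n(\varepsilon)$ such that, for each $T\ge1$, some $i<n$ satisfies
\[
 \|\nabla F(u)\|_{L^{q'}_{t,x}([T-\sigma_i,T-\sigma_{i+1}])}\le\varepsilon .
\]
Let $I:=[T-\sigma_{i+1},T]$. By \eqref{eq:past}, the free evolution from time $T-\sigma_i$ has $X(I)$ norm $O(\varepsilon)$. Duhamel's formula from that time, \eqref{eq:X}, and a continuity argument on $I$ give
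\[
 \|u\|_{X(I)}+\|\nabla F(u)\|_{L^{q'}_{t,x}(I)}\lesssim\varepsilon .
\]
Thus $u(T)-e^{i\sigma_{i+1}\Delta}u(T-\sigma_{i+1})$ is $O(\varepsilon)$ in $\dot H^1\subset L^r$.

By \eqref{eq:past} with $\beta=r_*$, the function $e^{i\sigma_{i+1}\Delta}u(T-\sigma_{i+1})-e^{iT\Delta}u(0)$ is $O(\sigma_n^{-2})$ in $L^{q_*}$. Finally, approximate $u(0)$ in $H^1$ by a Schwartz function. We obtain $u(T)=f_1+f_2$ with $\|f_1\|_r\lesssim\varepsilon$ and $\|f_2\|_{q_*}\le C_\varepsilon$, uniformly in $T\ge1$. Hence
\[
 \int_{|u(T)|>\lambda}|u(T)|^r\lesssim\varepsilon^r+C_\varepsilon^{q_*}\lambda^{r-q_*}.
\]
Let $\lambda\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\section{Proof of Lemma~\ref{lem:cross}}\label{app:B}
Write $x=(x_1,x')$, and let $\Delta'$ be the Laplacian in $x'$. The transverse variable is absent if $d=1$. We use the sign $+$ for $s\ge t$ and the sign $-$ for $s\le t$, and we put $\tau:=\max(s,t)$.

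\step1{The one-dimensional kernel}
We bound the kernel $k(t,s;x_1,y_1)$ of $e^{i(t-s)\partial_1^2}P^\pm$ for $x_1\ge\beta t$ and $y_1\le\alpha s$. Its phase is $\psi(\xi)=(x_1-y_1)\xi-(t-s)\xi^2$. Let $\gamma:=2\xi-\alpha$ for the sign $+$, and $\gamma:=\beta-2\xi$ for the sign $-$. On the support of the symbol we have $\gamma\ge h/3$. In both cases,
\[
 \psi'=(x_1-\beta t)+(\alpha s-y_1)+h\min(s,t)+|t-s|\gamma .
\]
Hence
\[
 \psi'\gtrsim\varrho:=(x_1-\beta t)+(\alpha s-y_1)+h\tau,\qquad|\psi''|\le2\psi'/\gamma .
\]
Decompose the symbol smoothly into dyadic pieces $\gamma\sim\lambda$, where $\lambda\gtrsim h$. The $m$th derivative of such a piece is $O(\lambda^{-m})$. Five integrations by parts bound its contribution by $C\lambda(\lambda\varrho)^{-5}$. Summing over $\lambda$ gives $|k|\lesssim h^{-4}\varrho^{-5}$.

Put $\widetilde H(s,x'):=\int k\,H(s,y_1,x')\,dy_1$, which depends on the parameters $t$ and $x_1$. By the Minkowski and H\"older inequalities,
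\begin{equation}\label{eq:Ht}
 \|\widetilde H(s)\|_{L^{r'}_{x'}}\lesssim h^{-4}(x_1-\beta t+h\tau)^{-5+1/r}\|H(s)\|_{L^{r'}_x}.
\end{equation}
The factor in front of $\|H(s)\|_{r'}$ has norm $O(h^{-9}\tau^{-4})$ in both $L^2$ and $L^r$ of $\{x_1\ge\beta t\}$. For such $x_1$, the function $C^\pm(t,x_1,\cdot)$ is the integral of $e^{i(t-s)\Delta'}\widetilde H(s)$ over the relevant range of $s$.

\step2{The $L^2$ bound}
Let $\sigma:=(d-1)(\frac12-\frac1r)$, so that $\sigma<2/a\le1$. The pair $(2/\sigma,r)$ is admissible in dimension $d-1$, and $2/\sigma>a$. So the dual Strichartz estimate in $x'$ and H\"older's inequality in time give
\[
 \Bigl\|\int_Ie^{-is\Delta'}\widetilde H\,ds\Bigr\|_{L^2_{x'}}\lesssim\|\widetilde H\|_{L^{a'}_sL^{r'}_{x'}(I)}
\]
for every interval $I\subset[n,n+1]$. Insert \eqref{eq:Ht}, take the $L^2_{x_1}$ norm, and sum over $n\ge1$. We obtain
\[
 \|C^\pm(t)\|_2\lesssim h^{-9}\sum_{n\ge1}\max(n,t)^{-4}\lesssim h^{-9}t^{-3}.
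\]

\step3{The Strichartz bound}
The dispersive estimate in $x'$ and \eqref{eq:Ht} give
\[
 \|C^\pm(t)\|_r\lesssim h^{-9}\int_1^\infty|t-s|^{-\sigma}\max(s,t)^{-4}\|H(s)\|_{r'}\,ds .
\]
Since $\sigma a/2<1$, the function $|t|^{-\sigma}$ is uniformly locally in $L^{a/2}$. Restrict $t$ to a unit interval in $I_j$ and $s$ to $[n,n+1]$. By Young's inequality, this part has $L^a_t$ norm $O(h^{-9}\max(n,2^j)^{-4})$. Summing over $n$ and over the $2^j$ unit intervals gives
\[
 \|C^\pm\|_{L^a_tL^r_x(I_j\cap[T_0,T])}\lesssim h^{-9}2^{-2j}.
\]
The $L^q_{t,x}$ bound follows by interpolation with Step~2.\qed

\end{document}
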